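\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Bun}{Bun}
\newcommand{\HT}{\hat{\HH}{}^{0}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
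\newcommand{\FF}{\mathbb{F}}
\newcommand{\Weil}{\mathcal{W}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}
\title[Rectifiers and unramified induction]{Rectifiers and unramified induction in every residue characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Fargues--Scholze $L$-packets attached to admissible characters of unramified elliptic tori, for every depth and every residue characteristic, and show that the rectifier of Adrian and Roe describes them. More generally, we transfer $L$-packets from unramified twisted Levi subgroups.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected reductive group over a $p$-adic field $K$, split by an unramified extension. Fargues and Scholze \cite{FS} attach a semisimple Langlands parameter $\varphi_\pi$ to each irreducible smooth representation $\pi$ of $G(K)$. Their construction does not say whether a given parameter $\varphi$ occurs, nor which representations make up the $L$-packet $\Pi_\varphi=\{\pi:\varphi_\pi=\varphi\}$.

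The first irreducible parameters to consider are those that send inertia into a torus. They should correspond to characters of unramified elliptic tori. For $\GL_n$ this correspondence involves a correction, the rectifier of Bushnell and Henniart \cite{BH}. Adrian and Roe \cite{AR} used the Tits group to propose a rectifier for general $G$. For semisimple $G$ and \emph{minimal} admissible characters they showed that it reproduces the packets of DeBacker--Reeder \cite{DR} and Reeder \cite{Re}, and they conjectured that a rectifier exists for all admissible characters.

Kaletha \cite{Ka} has since constructed packets in great generality when $p$ is not too small. Cotner and Feng \cite{CF1,CF2} proved that, for unramified tori, his parameters are those of Fargues and Scholze; for depth zero see also Cotner \cite{Co} and Fu \cite{Fu}. These comparisons start from an explicitly constructed representation. To see that a packet has no other members they use the exhaustion of Yu's construction \cite{Yu,Fi}, which requires that $p$ not divide the order of the Weyl group $W$. For $\GL_n$ and several classical groups, global methods describe the packets for all $p$ \cite{FS,DvHKZ}.

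For small $p$ these constructions miss many characters. If $p=2$, then a character of positive depth is quadratic on the last step of the filtration where it is nontrivial. When $-1\in W$ it is therefore never minimal. In $E_8$ the coroots on which it vanishes at that step can form a system of type $D_8$. This is not a Levi subsystem, so the character has no Howe factorization.

In this paper we remove all conditions on $p$ and on the character. Let $\chi$ be any admissible character of an unramified elliptic maximal torus $T$, and let $\varphi$ be the parameter that the rectifier of Adrian and Roe assigns to it. We show in Theorem \ref{thm:tori} that there is a bijection
$$\left\{\begin{array}{c}G(K)\text{-classes of pairs}\\ \text{stably conjugate to }(T,\chi)\end{array}\right\}\longrightarrow\Pi_\varphi .$$
Thus $\Pi_\varphi$ is nonempty and has exactly the size predicted by the local Langlands conjecture. Its members are characterized, without reference to parameters, by a character formula after unramified base change.

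This is a special case of Theorem \ref{thm:main}, which applies to every irreducible parameter $\varphi$, however wild. Such a $\varphi$ comes from a totally ramified parameter of an unramified twisted Levi subgroup $L$. We construct an analogue of Lusztig induction that carries representations of $L(K)$ with this parameter to virtual representations of $G(K)$ with parameter $\varphi$, up to an unramified central twist. It satisfies a scalar product formula, and for regular $\varphi$ it gives a bijection onto the packet. The question of which parameters occur is thereby reduced to the totally ramified case.

We use no construction of supercuspidal representations. From Cotner and Feng we take the following strategy: enlarge the residue field until $L$ is the centralizer of a torsion element, apply Feng's modular functoriality \cite{Fe}, and compare several primes using Scholze's independence of $\ell$ \cite{Sc}. We apply it to the regular representation rather than to a known representation, and we extract irreducible characters by orthogonality. The models for this step are Brauer's second main theorem, Suzuki's exceptional characters and the Glauberman correspondence. To show that nothing else lies in the packet we prove a geometric result, Theorem \ref{thm:rigid}: a supercuspidal representation that admits no congruences modulo a large prime cannot have an irreducible parameter that admits them.

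The paper is organized as follows. In \S\ref{section:FS} we recall what we need about the correspondence, and in \S\ref{section:parameters} we describe irreducible parameters and their congruences. In \S\ref{section:brauer} we relate characters of $G$ to characters of centralizers. In \S\ref{section:rigid} we prove Theorem \ref{thm:rigid}, and in \S\ref{section:bc} we construct base change. We prove the main theorem in \S\ref{section:main} and return to rectifiers in \S\ref{section:AR}.

\section{Notation and Preliminaries}\label{section:notation}

Let $K$ be a finite extension of $\QQ_p$, with uniformizer $\varpi$ and residue field of order $q$, and let $K_n/K$ be unramified of degree $n$. Write $I_K\subset\Weil_K$ for the inertia and Weil groups, and $\Fr$ for a Frobenius element corresponding to $\varpi$. For each prime $\ell\ne p$ we fix an isomorphism $\CC\cong\bar\QQ_\ell$, and we write $\FF=\bar\FF_\ell$ when $\ell$ is understood.

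The group $G$ splits over some $K_n$ but need not be quasi-split. Put ${}^LG=\hat G\rtimes\Weil_K$, where $\Fr$ acts by a pinned automorphism $\hat\theta$. A \emph{parameter} is a semisimple $L$-homomorphism $\varphi:\Weil_K\to{}^LG$, usually taken up to conjugacy. Its \emph{image} means its image in $\hat G\rtimes\langle\hat\theta\rangle$, and $S_\varphi$ is its centralizer in $\hat G$.

Let $A$ be the maximal split central torus of $G$ and set
$$\Lambda=X_*(A)(\varpi),\qquad \sG=G(K)/\Lambda .$$
Every irreducible representation has an unramified twist that is trivial on $\Lambda$. So we consider only representations of $\sG$, and only parameters for which $\varphi(\Fr)$ is killed by the natural map ${}^LG\to\hat A$. A superscript $1$ on a subgroup of $\hat G$ denotes the kernel of its map to $\hat A$.

By a \emph{twisted Levi} we always mean a $K$-subgroup $H\subset G$ that becomes a Levi subgroup over some $K_n$. It is \emph{elliptic} if $Z(H)^\circ/A$ is anisotropic. We put $\sH=H(K)/\Lambda$. If $\Sigma$ is a finite set of primes different from $p$, every compact element $x\in\sG$ has a $\Sigma$-part $x_\Sigma$, which has finite order.

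We normalize Haar measure so that open pro-$p$ subgroups have volume a power of $p$. Write $\Theta_\pi$ for the character of a supercuspidal representation $\pi$ of $\sG$, and $d(\pi)$ for its formal degree. Only finitely many such $\pi$ have vectors fixed by a given open subgroup. The $\Theta_\pi$ are orthonormal for the elliptic scalar product
$$\langle f,f'\rangle=\sum_T\frac1{|N_{G(K)}(T)/T(K)|}\int_{T(K)/\Lambda}|D_G(x)|f(x)\overline{f'(x)}\,dx,$$
where $T$ runs over the classes of elliptic maximal tori and each $dx$ has mass one. Following Schneider and Stuhler \cite[\S III.4]{SS}, let $F$ run over representatives for the orbits of facets in the building, with stabilizers $\sG_F$ and orientation characters $\epsilon_F$. For sufficiently deep members $U_F$ of their canonical filtrations,
\begin{equation}\label{eq:EP}
\begin{split}
\sum_F(-1)^{\dim F}\dim\Hom_{\sG_F}(\pi^{U_F}\otimes\epsilon_F,\pi')&=\dim\Hom_{\sG}(\pi,\pi'),\\
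\sum_F(-1)^{\dim F}\frac{\dim\pi^{U_F}}{\operatorname{vol}(\sG_F)}&=d(\pi)
\end{split}
\end{equation}
for all irreducible $\pi'$. In particular the $\Theta_\pi$ are linearly independent on compact elements.

\begin{lemma}\label{lem:defect}
Let $\ell\ne p$ and let $\pi$ be supercuspidal.
\begin{enumerate}
\item The number $d(\pi)^{-1}$ is $\ell$-integral.
\item If $d(\pi)$ is $\ell$-integral, then so is the central idempotent $e_\pi$ of $\pi$, and the reduction $\bar\pi$ is irreducible, projective and alone in its block.
\item If the character of a finite sum of supercuspidal representations vanishes on the compact $x$ with $x_\ell\ne1$, then the sum of their formal degrees is $\ell$-integral.
\end{enumerate}
\end{lemma}

\begin{proof}
The matrix coefficients of a stable lattice and its dual are integral and compactly supported, so Schur orthogonality gives (1). In (2), the map $v\otimes v^\vee\mapsto d(\pi)\langle\pi(\cdot)^{-1}v,v^\vee\rangle$ splits off the finite rank smooth endomorphisms of the lattice as a direct factor of the integral Hecke algebra. In (3), the character of $\sG_F/U_F$ on the $U_F$-fixed vectors vanishes on nontrivial $\ell$-elements. Its degree is then divisible by the order of a Sylow $\ell$-subgroup, and \eqref{eq:EP} applies.
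\end{proof}

\section{The correspondence of Fargues and Scholze}\label{section:FS}

\begin{theorem}[{\cite[Thms. I.9.6 and X.0.1]{FS}, \cite[Thm. 1.1]{Sc}}]\label{thm:FS}
The map $\pi\mapsto\varphi_\pi$ is defined over $\bar\QQ_\ell$ and over $\FF$, and the resulting map over $\CC$ is independent of $\ell$. It is compatible with the correspondence for tori, twisting, central characters, parabolic induction, Weil restriction, and homomorphisms inducing isomorphisms of adjoint groups.

If $\ell\nmid|\pi_0Z(G)|$, it comes from a homomorphism from the functions on the stack of parameters over $\bar\ZZ_\ell$ to the integral Bernstein center. Moreover the Hecke action on sheaves on $\Bun_G$ then extends to an action $*$ of the perfect complexes on that stack.
\end{theorem}

Passing to a $z$-extension, one sees that the compatibility with twisting includes the characters attached to unramified cocycles in $Z(\hat G)$.

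The next result was conjectured by Treumann and Venkatesh \cite{TV}. We write $\HT$ for Tate cohomology and $\Pi^{(\ell)}$ for the twist of $\Pi$ by the Frobenius of $\FF$.

\begin{theorem}[{\cite[Thms. 7.2.1, 9.1.1 and Ex. 9.1.2]{Fe}; see also \cite[\S\S1.4, 4]{CF2}}]\label{thm:feng}
Let $\sigma$ be an automorphism of $G$ of prime order $\ell\neq p$ with connected fixed group $H$. There is an $L$-homomorphism ${}^L\psi:{}^LH\to{}^LG$ over $\FF$ such that
$$\varphi_{\Pi^{(\ell)}}=({}^L\psi\circ\varphi_\pi)^{\mathrm{ss}}$$
whenever $\Pi$ is a $\sigma$-stable irreducible $\FF$-representation and $\pi$ is an irreducible subquotient of $\HT(\sigma,\Pi)$.
\begin{enumerate}
\item If $G=\Res_{K_\ell/K}H$ and $\sigma$ generates $\Gal(K_\ell/K)$, then composition with ${}^L\psi$ is restriction to $\Weil_{K_\ell}$.
\item If $\sigma$ is inner and $H$ is a twisted Levi, then ${}^L\psi|_{\hat H}$ is the Levi inclusion followed by the Frobenius endomorphism of $\hat G$.
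\end{enumerate}
\end{theorem}

Here $\varphi_{\Pi^{(\ell)}}$ is the Frobenius twist of $\varphi_\Pi$, up to an unramified twist in $Z(\hat G)^1$ coming from the choice of $\sqrt q$.

\section{Irreducible parameters}\label{section:parameters}

Let $H$ be a twisted Levi. Call an $L$-embedding ${}^LH\to{}^LG$ \emph{standard} if it extends the Levi inclusion of $\hat H$, is the identity on $1\rtimes I_K$, and commutes with the maps to $\hat A$. Frobenius acts on the based root datum of $\hat H$ by $w\hat\theta$ for some $w\in W$, and the Tits lift $\tilde w$ gives a standard embedding $j$ with $j(\Fr)=\tilde w\rtimes\Fr$.

For $z\in Z(\hat G)^1$, let $z\varphi$ agree with $\varphi$ on $I_K$ and send $\Fr$ to $z\varphi(\Fr)$. Write $[\varphi]$ for the finite set of conjugacy classes of the $z\varphi$.

\begin{lemma}\label{lem:standard}
If $H$ is elliptic, any two standard embeddings differ, up to conjugacy, by such a twist. If $H$ is an elliptic maximal torus, they are conjugate.
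\end{lemma}

\begin{proof}
Their values at $\Fr$ differ by an element of $Z(\hat H)^1$. This group is generated by $Z(\hat G)^1$ and the torus $(Z(\hat H)\cap\hat G_{\mathrm{der}})^\circ$, on which $1-\Fr$ is surjective. If $H$ is a torus, then $Z(\hat H)^1$ is itself a torus on which $1-\Fr$ is surjective.
\end{proof}

If $\cB$ is a union of sets $[\varphi]$ and $H$ is elliptic, let $\Pi_\cB(H)$ be the set of irreducible representations $\tau$ of $\sH$ with $j\circ\varphi_\tau\in\cB$. By the lemma, any standard embedding may be used here. If $H$ is not elliptic we put $\Pi_\cB(H)=\emptyset$.

From now on we fix an \emph{irreducible} parameter $\varphi$, meaning that $S_\varphi^1$ is finite. Its image is finite, and the members of $\Pi_{[\varphi]}(H)$ are supercuspidal by Theorem \ref{thm:FS}. Set
$$\hat C=Z_{\hat G}(\varphi(I_K))^\circ,\qquad\hat L=Z_{\hat G}(\hat C).$$
The automorphism $\varphi(\Fr)$ of the reductive group $\hat C$ has finite order and finitely many fixed points on the derived group. So $\hat C$ is a torus, $\hat L$ is a Levi subgroup, and $\hat C=Z(\hat L)^\circ$. If a parameter of a twisted Levi $H$ maps into $[\varphi]$, then a conjugate of $Z(\hat H)^\circ$ lies in $\hat C$, and hence
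\begin{equation}\label{eq:dim}
\dim Z(H)\le\dim\hat C .
\end{equation}

\begin{definition}\label{def:pair} $ $
\begin{enumerate}
\item We call $\varphi$ \emph{totally ramified} if $\hat L=\hat G$.
\item We call $\varphi$ \emph{regular} if every $g\in\hat G$ that conjugates $\varphi$ to some $z\varphi$ lies in $\hat L$.
\item A \emph{pair for} $\varphi$ is an elliptic twisted Levi $L$ with $\dim Z(L)=\dim\hat C$, together with some $\tau\in\Pi_{[\varphi]}(L)$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:factor}
There is an elliptic twisted Levi $L\subset G$ dual to $\hat L$ and a totally ramified irreducible parameter $\varphi_L$ with $\varphi=j\circ\varphi_L$.
\end{lemma}

\begin{proof}
We may suppose that $\hat L$ is standard. Then $\varphi(I_K)\subset\hat L\times I_K$ and $\varphi(\Fr)\in\hat L\tilde w\rtimes\Fr$, where $w\hat\theta$ preserves the simple roots of $\hat L$. A twisted Coxeter element of the coset $W_{\hat L}w\hat\theta$ is elliptic for $G$. It defines an elliptic unramified torus, which embeds in $G$ because elliptic tori transfer to all inner forms \cite[\S10]{Ko}. The root system of $\hat L$ then defines a twisted Levi containing this torus.
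\end{proof}

Call a prime \emph{large} if it exceeds a bound that depends only on $p$, the root datum of $G$ with $\hat\theta$, and the image of $\varphi$. We will increase the bound finitely many times. We take it to work at once for all elliptic twisted Levis, their simply connected covers, and their finitely many parameters arising from $[\varphi]$. It does not depend on $q$.

For a finite set $\Sigma$ of large primes, let $\cD_\Sigma$ be the finite group of $\Weil_K$-equivariant homomorphisms $\lambda:I_K\to\hat C$ whose order involves only primes in $\Sigma$. Let $\lambda\varphi$ be the parameter equal to $\lambda\cdot\varphi$ on $I_K$ and to $\varphi$ at $\Fr$. It is irreducible, with the same torus $\hat C$, and $S_{\lambda\varphi}\subset S_\varphi$. We call any parameter obtained in this way a \emph{large twist} of $\varphi$. For a large twist $\varphi'$ put
$$\cB_\Sigma(\varphi')=\bigcup_{\lambda\in\cD_\Sigma}[\lambda\varphi'].$$

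\begin{lemma}\label{lem:component}
Let $\ell$ be large and let $\varphi'$ be a large twist whose image has order prime to $\ell$. The connected component of $\varphi'$ in the stack of parameters over $\bar\ZZ_\ell$ is $[Y/S_{\varphi'}]$, where $Y$ is the finite local scheme of equivariant homomorphisms $\lambda:\ZZ_\ell(1)\to\hat C$. The universal parameter on it is $\lambda\varphi'$.
\end{lemma}

\begin{proof}
Let $I^\ell$ be the kernel of $I_K\to\ZZ_\ell(1)$. The restriction of a parameter to $I^\ell$ is locally constant up to conjugacy and has smooth centralizer \cite[App. A]{DHKM1}. After fixing this restriction, parameters are cocycles of $\Weil_K/I^\ell$ in the centralizer of $\varphi'(I^\ell)=\varphi'(I_K)$. On our component they take values in its identity component $\hat C$. The inertial part of such a cocycle is a point of $Y$. Its value at $\Fr$ lies in $(\hat C^1)^\circ$, where $1-\Fr$ is an \'etale isogeny, so it can be removed by conjugation.
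\end{proof}

Let $\cB=\cB_\Sigma(\varphi')$ and $\ell\in\Sigma$. By the lemma, $\cB$ is the set of $\bar\QQ_\ell$-points of an open and closed substack. For elliptic $H$ its preimage under $j$ gives, by Theorem \ref{thm:FS}, an $\ell$-integral central idempotent $e_H$ for $\sH$. In characteristic zero $e_H$ selects $\Pi_\cB(H)$. Over $\FF$ it selects the representations whose parameters map into the reduction of $\cB$. If $H$ is not elliptic we put $e_H=0$.

\section{Characters and the Brauer homomorphism}\label{section:brauer}

\begin{lemma}
Suppose that the order of $t\in\sG$ is a product of large primes. Then the centralizer of $t$ is $\sH$ for a twisted Levi $H$.
\end{lemma}

\begin{proof}
As the primes are large, $t$ lifts to an element of $G(K)$ of the same order, and $H=Z_G(t)$ is a connected Levi subgroup over $\bar K$. Let $T$ be a maximal $K$-torus of $H$. Inertia acts on $X^*(T)$ through $W$. It preserves evaluation at $t$, whose values are unramified roots of unity, so it acts through the Weyl group of $H$. Thus $Z(H)^\circ$ is unramified.
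\end{proof}

Let $\sigma$ be as in case (1) or (2) of Theorem \ref{thm:feng}. For a $\sigma$-stable open pro-$p$ subgroup $J$ put $J_H=J\cap\sH$. We recall from \cite{TV} that $\HT(\sigma,Q^J)=\HT(\sigma,Q)^{J_H}$ for smooth $\FF[\sG\rtimes\langle\sigma\rangle]$-modules $Q$, and that restriction of functions is an isomorphism of algebras
$$\HT(\sigma,\FF[J\backslash\sG/J])\cong\FF[J_H\backslash\sH/J_H].$$
So a $\sigma$-invariant central idempotent $e$ for $\sG$ gives a central idempotent $\Br(e)$ for $\sH$ over $\FF$.

\begin{lemma}\label{lem:fiber}
An irreducible $\FF$-representation $\tau$ of $\sH$ on which $\Br(e)=1$ is a subquotient of $\HT(\sigma,\Pi)$ for some $\sigma$-stable irreducible $\Pi$ on which $e=1$.
\end{lemma}

\begin{proof}
We use an Artin--Rees argument (compare \cite{CF2}). For small $J$ and $Q=e\FF[\sG/J]$, the module $\HT(\sigma,Q)=\Br(e)\FF[\sH/J_H]$ surjects onto $\tau$. Let $Z$ be the ring of $\sigma$-invariants in the center of $\FF[J\backslash\sG/J]$. By \cite{DHKM2}, $Z$ is finitely generated and $Q$ is admissible over $Z$. A maximal ideal $\mathfrak m\subset Z$ kills $\tau^{J_H}$. For large $r$ we have $\mathfrak m^rQ^J\cap(Q^J)^\sigma\subset\mathfrak m(Q^J)^\sigma$, so the kernel of
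$$\HT(\sigma,Q^J)\to\HT(\sigma,Q^J/\mathfrak m^rQ^J)$$
maps to zero in $\tau^{J_H}$. Hence $\tau$ is a subquotient of $\HT(\sigma,Q/\mathfrak m^rQ)$. The module $Q/\mathfrak m^rQ$ is finitely generated and admissible, so it has finite length. Since $\HT$ is half exact, we may replace it by an irreducible $\sG\rtimes\langle\sigma\rangle$-subquotient. That subquotient is irreducible under $\sG$, because induced modules have no Tate cohomology.
\end{proof}

\begin{lemma}\label{lem:br}
Let $\cB=\cB_\Sigma(\varphi')$ and $\ell\in\Sigma$. Let $t\in\sG$ have $\ell$-power order and centralizer $\sH$. Modulo $\ell$, restriction of functions carries $e_G$ to $e_H$.
\end{lemma}

\begin{proof}
Passing through the centralizers of the powers of $t$, we may assume that $\sigma=\operatorname{Ad}(t)$ has order $\ell$. Undoing the Frobenius twist in Theorem \ref{thm:feng}, we get an $L$-embedding $j_t$ on $\FF$-points that extends the Levi inclusion and satisfies $\varphi_\Pi=(j_t\circ\varphi_\tau)^{\mathrm{ss}}$. It differs from $j$ by a cocycle in $Z(\hat H)$. Taking $\Pi$ and $\tau$ trivial shows that $j_t$ is standard. Now apply Lemma \ref{lem:fiber} to $e_G$ and to $1-e_G$. We find that $\Br(e_G)$ is $1$ on $\tau$ exactly when $j_t\circ\varphi_\tau$ lies in the reduction of $\cB$. If $H$ is not elliptic this never happens, and otherwise Lemma \ref{lem:standard} finishes the proof.
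\end{proof}

Let $\cV_G(\cB)$ be the span of the $\Theta_\pi$ for $\pi\in\Pi_\cB(G)$, regarded as functions on the regular compact elements. Define $\cV_H(\cB)$ in the same way. For a $\Sigma$-element $t$, let $\sG[t]$ be the set of compact $x$ with $x_\Sigma$ conjugate to $t$. Let $\cV_G(\cB)[t]$ be the subspace of functions supported there. If $H=Z_G(t)$, then conjugacy classes in $\sG[t]$ correspond to conjugacy classes in $\sH[t]=\{x\in\sH:x_\Sigma=t\}$.

We will use one fact about coprime action. If $x\in\sH[t]$ normalizes an open pro-$p$ subgroup $J$, the Schur--Zassenhaus theorem shows that conjugation is a measure preserving bijection $J\times^{J_H}xJ_H\to xJ$. Therefore
\begin{equation}\label{eq:mean}
\tr(x\mid\pi^J)\ \text{ is the mean of $\Theta_\pi$ over $xJ_H$.}
\end{equation}

\begin{proposition}\label{prop:sections}
Let $\cB=\cB_\Sigma(\varphi')$. Then $\cV_G(\cB)=\bigoplus_t\cV_G(\cB)[t]$, where $t$ runs over the classes of $\Sigma$-elements. For $H=Z_G(t)$, restriction to $\sH[t]$ is an isometric isomorphism
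$$\cV_G(\cB)[t]\xrightarrow{\ \sim\ }\cV_H(\cB)[t].$$
\end{proposition}

\begin{proof}
On $\sH[t]$ a root outside $H$ takes values that are not congruent to $1$. So $|D_G|=|D_H|$ there and restriction is an isometry. For the remaining claims we may treat the primes of $\Sigma$ one at a time. Thus we keep $\cB$ but form the sets $\sG[t]$ using a single $\ell\in\Sigma$.

Let compact elements $x,y$ normalize open pro-$p$ subgroups $J,J'$. The lattice $M=e_G\bar\ZZ_\ell[J\backslash\sG/J']$ has finite rank, and
$$\tr((x,y)\mid M)=\sum_{\pi\in\Pi_\cB(G)}\tr(x\mid\pi^J)\tr(y^{-1}\mid\pi^{J'}).$$
Since $M$ is a summand of a permutation module, this trace is the value at the $\ell$-regular part of $(x,y)$ of the Brauer character of the Brauer quotient of $M$ at $\langle(x_\ell,y_\ell)\rangle$ \cite{Br}. By coprime action, a double coset fixed by $(x_\ell,y_\ell)$ contains a fixed element. So the trace vanishes unless $x_\ell$ and $y_\ell$ are conjugate. If $x_\ell=y_\ell=t$, the Brauer quotient is $e_H\FF[J_H\backslash\sH/J'_H]$ by Lemma \ref{lem:br}, and the trace equals
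$$\sum_{\tau\in\Pi_\cB(H)}\tr(x\mid\tau^{J_H})\tr(y^{-1}\mid\tau^{J'_H}).$$

Now take $x$ regular and let $J$ shrink. For $y\in\sH[t]$, we see that the function $\sum_\pi\tr(y^{-1}\mid\pi^{J'})\Theta_\pi$ is supported on $\sG[t]$, and that on $\sH[t]$ it equals $\sum_\tau\tr(y^{-1}\mid\tau^{J'_H})\Theta_\tau$. As $t$, $y$ and $J'$ vary, the first functions span $\cV_G(\cB)$, by \eqref{eq:EP}. This gives the direct sum. The same argument for $H$ shows that the second functions span $\cV_H(\cB)[t]$.
\end{proof}

\section{Parameters of projective representations}\label{section:rigid}

In this section $G$ is semisimple and simply connected, $\ell$ is large, and sheaves have coefficients in $\FF$. Let $\hat{\mathfrak c}$ be the Lie algebra of $\hat C$ over $\FF$. It is an unramified representation of $\Weil_K$.

\begin{theorem}\label{thm:rigid}
Let $\pi$ be an irreducible $\FF$-representation of $G(K)$ that is projective and alone in its block. If $\varphi_\pi$ is the reduction of a large twist of $\varphi$, then $\HH^1(\Weil_K,\hat{\mathfrak c})=0$.
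\end{theorem}

The proof uses a class of degree two whose commutator with a Hecke operator is supported on the diagonal. For algebraic curves the class is the Chern class of the determinant bundle, studied by Ginzburg and Yun--Zhu \cite{YZ}. Commutators of this kind appear in work of Ben-Zvi--Sakellaridis--Venkatesh \cite{BZSV} and Liu--Wang \cite{LW}, and Feng--Yun--Zhang \cite{FYZ} study how characteristic classes change under a modification.

Let $X=\mathrm{Div}^1$ over $\bar\FF_q$. It is proper and cohomologically smooth of dimension one, and representations of $\Weil_K^m$ embed fully faithfully in sheaves on $X^m$ \cite[\S\S II.1, IV.7]{FS}. The $\ell$-th roots of unity on the universal divisor define a local system $\FF(1)$ on $X$.

For $(y,x)\in X^2$, the line bundle $\mathcal O(x)|_y$ is trivialized away from the diagonal $\Delta$. So it has a Chern class $\delta\in\HH^2_\Delta(X^2,\FF(1))$, the twist being taken at $y$. We claim that $\delta$ is an isomorphism $\FF\to\Delta^!\FF(1)[2]$. As $\Delta$ is a section of a smooth map, this may be checked for a fixed geometric point $y$. On the Banach--Colmez space of $\mathcal O(1)$ the section defining $\delta$ is evaluation at $y$, which is a pro-\'etale $K$-torsor over the affine line \cite[\S II.2]{FS}. Since $K$ is locally pro-$p$, the claim follows from purity for $0\in\mathbb A^1$. By Poincar\'e duality the image $[\Delta]$ of $\delta$ in $\HH^2(X^2,\FF(1))$ is nonzero.

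Let $V$ be the adjoint representation of ${}^LG$, and let $\cS_V$ and $\cS=\cS_{V\boxtimes V}$ be the Satake sheaves on the local Hecke stacks with one and two legs \cite[Ch. VI]{FS}. The sheaf $\cS$ is a convolution in two ways, according to the order of the modifications. So a class $\eta$ of degree two on the support of $\cS_V$, acting at the first leg, gives two maps
$$\eta',\eta'':\cS\to\cS(1)[2].$$
Let $i$ be the inclusion of the fiber over $\Delta$. Since $\cS$ is universally locally acyclic over $X^2$, the class $\delta$ identifies $i^!\cS(1)[2]$ with $i^*\cS=\cS_{V\otimes V}$. Hence
\begin{equation}\label{eq:purity}
\Hom(\cS,i_*i^!\cS(1)[2])=\End_{{}^LG}(V\otimes V).
\end{equation}
We write $\Omega\delta:\cS\to\cS(1)[2]$ for the map given by an element $\Omega$ of this space. For weights $\mu,\nu$ of $\hat G$ put $B(\mu,\nu)=\sum_\alpha\langle\alpha,\mu\rangle\langle\alpha,\nu\rangle$, the sum being over the roots of $G$.

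\begin{lemma}\label{lem:commutator}
There are $\eta$ and $\Omega$ with $\eta'-\eta''=\Omega\delta$, such that the component of $\Omega$ from $V_\mu\otimes V_\nu$ to itself is the scalar $\pm B(\mu,\nu)$. The sign is independent of $\mu$ and $\nu$.
\end{lemma}

\begin{proof}
We first define $\eta$. Consider the bounded local Hecke stack $Z$ with legs $x,y$ and no modification at $y$. It classifies pairs of bundles $\mathcal E,\mathcal E'$ identified away from $x$. Restricting their adjoint bundles to $y$ gives two maps to the stack of vector bundles on the divisor $y$, and these maps are isomorphic away from $\Delta$. Fix a cocycle for $\mathrm{ch}_2$ on that stack. The difference of its two pullbacks is a class in $\HH^4_{Z_\Delta}(Z,\FF(2))$. Now $Z$ is the quotient of (bounded Grassmannian)${}\times X$ by the positive loop group, which we may replace by a smooth quotient \cite[Prop. VI.4.1]{FS}. So $\delta$ identifies this group with $\HH^2(Z_\Delta,\FF(1))$. As $Z_\Delta$ is the Hecke stack with one leg, we obtain a class $\eta$ on it.

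Suppose that $G$ is split and that the modification comes from one of Borel bundles, of degree $\mu$. The adjoint bundle is then filtered. Its line bundle $\mathcal L_\alpha$ is replaced by $\mathcal L_\alpha(mx)$ with $m=\langle\alpha,\mu\rangle$, which changes $\mathrm{ch}_2$ by $m\delta c_1(\mathcal L_\alpha)+m^2\delta^2/2$. Thus
\begin{equation}\label{eq:eta}
\eta=\sum_\alpha\langle\alpha,\mu\rangle\,c_1(\mathcal L_\alpha|_x)+(\text{a class on $X$ depending only on }\mu).
\end{equation}

Return to general $G$ and fix a cocycle for $\eta$. Away from $\Delta$ the two convolution stacks are canonically isomorphic, compatibly with their maps to the Hecke stack of the first leg. This gives a homotopy between $\eta'$ and $\eta''$ there. By \eqref{eq:purity} it determines $\Omega$ with $\eta'-\eta''=\Omega\delta$. The construction commutes with \'etale base change on $X^2$. If $K_n$ splits $G$, then near the diagonal of $(\mathrm{Div}^1_{K_n})^2$ all of these data are those of the split group over $K_n$. So we may compute $\Omega$ assuming that $G$ is split.

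Pull back to the Grassmannian over $X^2$ and take compactly supported cohomology along the semi-infinite orbit of total degree $\xi$ \cite[\S\S VI.7, VI.9]{FS}. Up to a shift we get the local system $\bigoplus_{\mu+\nu=\xi}V_\mu\boxtimes V_\nu$, in which each summand is constant up to Tate twists. In either convolution space the preimage of the orbit is stratified by the pairs $(\mu,\nu)$. The resulting filtration has these summands as graded pieces and is split by them, since away from $\Delta$ the strata are open and closed. Cup product preserves the filtration. So the diagonal component of $\eta'$ or $\eta''$ at $(\mu,\nu)$ is the restriction of $\eta$ to that stratum, given by \eqref{eq:eta}. In one order the modification at $x_1$ starts from the trivial bundle, and in the other it starts from $\mathcal L_\alpha=\mathcal O(\langle\alpha,\nu\rangle x_2)$. The difference is $\pm B(\mu,\nu)[\Delta]$. Since $[\Delta]\ne0$, this proves the lemma.
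\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Regard $\pi$ as a compact sheaf on $\Bun_G$ by extension by zero. It lies over a component $[Y/S]$ as in Lemma \ref{lem:component}, where $S$ is finite of order less than $\ell$. Sheaves over this component vanish on the nonbasic strata, whose representations have reducible parameters \cite[Thm. IX.7.2]{FS}. So they are complexes of $G(K)$-representations.

For a representation $\rho$ of $S$, put $m_\rho=\sum_i\dim\Ext^i(\pi,\rho*\pi)\,u^i$. This Laurent polynomial counts the shifts of $\pi$ that are direct summands of the compact object $\rho*\pi$. Therefore, coefficient by coefficient,
$$m_\rho^r\le m_{\rho^{\otimes r}}\le(\dim\rho)^r\,m_{\FF[S]}\qquad\text{for all }r .$$
It follows that $m_\rho$ is a constant, at most $\dim\rho$. Every vector bundle on $[Y/S]$ comes from some $\rho$. Hence
\begin{equation}\label{eq:degree}
\RHom(\mathcal U*\pi,\mathcal U'*\pi)\ \text{ lies in degree $0$ for all vector bundles $\mathcal U,\mathcal U'$.}
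\end{equation}

Put $P=\FF[S]*\pi$ and $N=\Hom(P,\pi)$. Then $1\le\dim N\le|S|$, so $\dim N$ is nonzero in $\FF$. Writing $T_V$ for Hecke operators, consider the local system on $X^2$
$$M=\RHom(P,T_{V\boxtimes V}\pi)=N\otimes V\otimes V .$$
The second equality holds because $\FF[S]$ is the direct image of $\mathcal O_Y$. The space $N$ is an $\mathcal O_Y$-module, and $\Weil_K^2$ acts through the universal parameter. That parameter differs from $\varphi$ by elements of $\hat C$, so the action of $\hat{\mathfrak c}$ on the two copies of $V$ is a map of local systems $\hat{\mathfrak c}\boxtimes\hat{\mathfrak c}\to\End(M)$. For $a\in\HH^1(X,\hat{\mathfrak c})$, $b\in\HH^1(X,\hat{\mathfrak c}(1))$ and $\omega:M\to M(1)[2]$, we may therefore form
$$I(\omega)=\int_{X^2}\tr\bigl(\omega\cup(a\boxtimes b)\bigr)\in\FF .$$

We claim that $I(\eta')=I(\eta'')=0$. For one order, the map on $M$ is induced by $\eta:T_V\pi\to T_V\pi(1)[2]$ at the first leg. For the other, adjunction gives $M=\RHom(T_{V^\vee}P,T_V\pi)$, with $T_{V^\vee}$ at the first leg, and the map is induced by the transpose of $\eta$ on $T_{V^\vee}P$. In both cases it is the image of a class $\epsilon\in\HH^2(X,\mathcal A(1))$ under a map $\mathrm{pr}_1^*\mathcal A\to\End(M)$. Here $\mathcal A$ is the endomorphism complex of $T_V\pi$ or of $T_{V^\vee}P$, and it lies in degree $0$ by \eqref{eq:degree}. Then $\epsilon\cup a$ lies in the third cohomology of a local system on $X$, which is zero. This proves the claim.

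By Lemma \ref{lem:commutator} we get $I(\Omega\delta)=0$. But $I(\Omega\delta)$ is a nonzero multiple of
$$\dim N\cdot\int_X\beta(a\cup b),\qquad\text{where }\ \beta(v,v')=\tr\bigl(\Omega\circ(v\otimes v')\mid V\otimes V\bigr).$$
On a Cartan subalgebra containing $\hat{\mathfrak c}$ we have $\beta(v,v')=\pm\sum_{\mu,\nu}B(\mu,\nu)\mu(v)\nu(v')$, the sum being over pairs of roots of $\hat G$. This is the reduction of a definite integral form. As $\hat C$ is the connected center of a Levi subgroup and $\ell$ is large, $\beta$ is nondegenerate on $\hat{\mathfrak c}$. Since $b$ is arbitrary, duality gives $a=0$.
\end{proof}

\section{Unramified base change}\label{section:bc}

We return to general $G$. Consider the groupoid whose objects are the elliptic twisted Levis, a morphism $H'\to H$ being a coset $g\in G(K)/H'(K)$ with ${}^gH'=H$. There are at most $|W|$ morphisms between two objects. Write $\varphi_n=\varphi|_{\Weil_{K_n}}$.

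Part (3) below is a Glauberman correspondence. For representations from Yu's construction, a base change of this kind is given in \cite{CF2}.

\begin{proposition}\label{prop:bc}
There are infinitely many primes $n$ with the following properties.
\begin{enumerate}
\item The parameters $\varphi_n$ and $\varphi$ have the same image, with the same images of inertia and of Frobenius.
\item Extension of scalars is an equivalence between the groupoids over $K$ and $K_n$.
\item For each elliptic $H$ there is a bijection $\tau\mapsto\tau_n$ from $\Pi_{[\varphi]}(H)$ to the set of Galois invariant members of $\Pi_{[\varphi_n]}(H_{K_n})$. It is characterized by $\Br(e_{\tau_n})=e_\tau$ modulo $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a sufficiently divisible integer $N$, and a number field over which the members of $[\varphi]$ are defined. Let $n\equiv1\pmod N$ be a large prime that splits completely in this field. We also take $n$ greater than $\Phi_d(q)$ for every order $d$ of an element of $W\rtimes\langle\hat\theta\rangle$, where $\Phi_d$ is the cyclotomic polynomial. Then (1) is clear. Let $\sigma$ generate $\Gal(K_n/K)$.

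By Kottwitz's description \cite{Ko}, restriction $\HH^1(K,H)\to\HH^1(K_n,H)$ is multiplication by $n$ on a fixed finite group, so it is bijective. Since $n>|W|$, $\sigma$ fixes every morphism over $K_n$ between objects defined over $K$. Such a coset has a $K$-point because $\HH^1(K_n/K,H'(K_n))$ is trivial. This gives full faithfulness. Next, an elliptic twisted Levi over $K_n$ is given by an elliptic unramified maximal torus $T'$ and a Frobenius stable set of roots. Since $(w\hat\theta)^n=w\hat\theta$ for all $w$, the torus $T'$ is stably conjugate to $T_{K_n}$ for some elliptic unramified $T\subset G$. The corresponding class in $\ker(\HH^1(K_n,T)\to\HH^1(K_n,G))$ descends to $K$. So a $G(K_n)$-conjugate of $T'$ descends, together with the set of roots. This proves (2).

For (3) we work modulo $\ell=n$. Since $\Phi_d(q^n)\equiv\Phi_d(q)$, the prime $n$ does not divide the pro-order of any compact subgroup of $H(K_n)/\Lambda$, and $\cD_{\{n\}}$ is trivial over both fields. So $[\varphi]$ and $[\varphi_n]$ define integral idempotents $e$ and $e_n$, and Lemma \ref{lem:defect}(2) applies to every supercuspidal representation.

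We claim that $\Br(e_n)=e$. The reduction of $[\varphi_n]$ is stable under the Frobenius of $\FF$, and restriction maps $[\varphi]$ onto $[\varphi_n]$. By Lemma \ref{lem:fiber} and Theorem \ref{thm:feng}(1), it suffices to show that a parameter $\varphi''$ over $\FF$ that agrees on $\Weil_{K_n}$ with the reduction of some $\varphi'\in[\varphi]$ is equal to that reduction. Write $\varphi''(\Fr)=c\,\varphi'(\Fr)$. Then $c$ centralizes $\varphi'(I_K)$. It also commutes with $\varphi''(\Fr)^n=\varphi'(\Fr)^n$, and hence with $\varphi'(\Fr)$. So $c\in S^1_{\varphi'}$ and $c^n=1$, which gives $c=1$.

It follows that $e=\sum\Br(e_\Pi)$, where $\Pi$ runs over the $\sigma$-invariant members of $\Pi_{[\varphi_n]}(H_{K_n})$. For $\sigma$-stable $J$, the algebra $\End(\bar\Pi^J)$ is a direct factor of the Hecke algebra, and so is a permutation module for $\sigma$. By Dade's theorem \cite[\S28]{Th} its Brauer quotient is a matrix algebra or zero. Thus $\Br(e_\Pi)$ is zero or equals $e_\tau$ for a single $\tau$.

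It remains to exclude zero. The ranks of $H$ over $K$ and $K_n$ agree, so the facets in \eqref{eq:EP} may be chosen $\sigma$-stable. By Lemma \ref{lem:defect}(1), some $\dim\Pi^{U_F}$ is prime to $n$. The identity of $\End(\bar\Pi^{U_F})$ then has nonzero trace, so it is not a norm from $\langle\sigma\rangle$.
\end{proof}

By its characterization, the bijection in (3) commutes with the morphisms of the groupoid and with field automorphisms that commute with $\sigma$.

\section{$L$-packets for general reductive groups}\label{section:main}

We give the free abelian group $\ZZ[\Pi_{[\varphi]}(G)]$ the scalar product for which its basis is orthonormal.

\begin{theorem}\label{thm:main}
Let $G$ be a connected reductive group over a $p$-adic field, split by an unramified extension, and let $\varphi$ be an irreducible parameter. To each pair $(L,\tau)$ for $\varphi$ one can attach $R(L,\tau)\in\ZZ[\Pi_{[\varphi]}(G)]$ so that the following hold.
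\begin{enumerate}
\item For any two pairs,
$$\langle R(L,\tau),R(L',\tau')\rangle=\#\{g\in G(K)/L'(K):{}^g(L',\tau')=(L,\tau)\}.$$
\item If $\varphi$ is regular, then $R(L,\tau)$ is irreducible up to sign, and $\pm R$ is a bijection from the $G(K)$-classes of pairs for $\varphi$ onto $\Pi_{[\varphi]}(G)$.
\end{enumerate}
\end{theorem}

We first prove the theorem over a larger field. Apply Proposition \ref{prop:bc} twice, with distinct primes $n_1$ and $n_2$, and put $E=K_{n_1n_2}$ and $\varphi_E=\varphi|_{\Weil_E}$. For $i=1,2$ and each order $d\ge2$ of an element of $W\rtimes\langle\hat\theta\rangle$, Zsigmondy's theorem gives a prime $\ell_{d,i}$ modulo which $q$ has order $dn_i$. This prime exceeds $n_i$, so it is large, and $q_E=q^{n_1n_2}$ has order $d$ modulo it. The sets $\Sigma_i=\{\ell_{d,i}\}_d$ are disjoint.

Until the end of the proof of Proposition \ref{prop:exhaust} we work over $E$. Put $\cD_i=\cD_{\Sigma_i}$. Let $\varphi'=\lambda\varphi_E$ with $\lambda\in\cD_1\cD_2$, where we require $\lambda=1$ unless $\varphi$ is regular, and put $\cB_i=\cB_{\Sigma_i}(\varphi')$. Then
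\begin{equation}\label{eq:separate}
\cB_1\cap\cB_2=[\varphi'],\qquad[\lambda'\varphi']\ne[\varphi']\ \text{ for }1\ne\lambda'\in\cD_1\cD_2 .
\end{equation}
For $\lambda=1$ this is seen from the order of the image of inertia. Suppose that $\varphi$ is regular and that $g$ conjugates $\lambda\varphi_E$ to $z\lambda'\varphi_E$. Taking parts prime to $\Sigma_1\cup\Sigma_2$ on inertia, we see that $g$ conjugates $\varphi_E$ to $z\varphi_E$. So $g$ centralizes $\hat C$ and $\lambda=\lambda'$. This proves \eqref{eq:separate}.

Let $L$ be an elliptic twisted Levi with $\dim Z(L)=\dim\hat C$, and let $D_i=D_i(L)$ be the finite group of $\Sigma_i$-elements of $Z(L)(E)$. Since the primes are large, $D_i$ maps isomorphically onto the $\Sigma_i$-torsion of the abelianized torus of $L$. Hence
$$\sL=D_1\times D_2\times\sL_0 .$$
By the correspondence for tori, twisting by characters of $D_i$ has the effect of twisting parameters by $\cD_i$. We record three facts.

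\begin{enumerate}
\item[(a)] The members of $\Pi_{\cB_i}(L)$ are the twists of the members of $\Pi_{[\varphi']}(L)$ by characters of $D_i$. By \eqref{eq:separate}, distinct members of $\Pi_{[\varphi']}(L)$ have distinct restrictions to $\sL_0$.
\item[(b)] Their characters vanish on compact elements whose $\Sigma_i$-part is not central. This follows from Proposition \ref{prop:sections} for $L$ and from \eqref{eq:dim}.
\item[(c)] The group $D_i$ contains \emph{generic} elements, meaning elements $t$ with $Z_G(t)=L$.
\end{enumerate}
To see (c), note that a root outside $L$ is nonzero on some Frobenius eigenspace in $X_*(Z(L))\otimes\CC$ whose eigenvalue has order $d\ge2$. It is then nonzero on all those of order $d$, and it remains so modulo the large prime $\ell=\ell_{d,i}$. One of these reductions is the $\ell$-torsion of $D_i$. Finally, an $\FF_\ell$-vector space is not a union of fewer than $\ell$ hyperplanes.

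For $t\in D_i$, the notation $\sL[t]$ refers to $\Sigma_i$-parts.

\begin{proposition}\label{prop:m}
For $\pi\in\Pi_{[\varphi']}(G)$ there are unique integers $m(\pi,\tau)$, almost all zero, such that for $i=1,2$ and every generic $t\in D_i$,
$$\Theta_\pi=\sum_{\tau\in\Pi_{[\varphi']}(L)}m(\pi,\tau)\,\Theta_\tau\qquad\text{on }\sL[t].$$
\end{proposition}

\begin{proof}
Characters of $D_i$ are constant on $\sL[t]$. So Proposition \ref{prop:sections} for $\cB_i$, together with (a), gives such a formula with complex coefficients depending on $t$. For generic $t_1\in D_1$ and $t_2\in D_2$, the $\Theta_\tau$ are linearly independent on $\sL[t_1]\cap\sL[t_2]$, by (a) and (b). So the coefficients for $t_1$ and $t_2$ agree, and they depend on neither element.

To prove integrality, apply \eqref{eq:EP} to the restriction of $\tau$ to $D_2\times\sL_0$. Let $\mathsf K_F$ be the facet stabilizers in this group and put $\tau_F=\tau^{U_F}\otimes\epsilon_F$. Choose open pro-$p$ subgroups $J_F\subset\sG$, normalized by $D_1\times\mathsf K_F$, with $J_F\cap\sL\subset U_F$. By (b), the character of $\tau_F$ is supported on elements of $\mathsf K_F$ with trivial $\Sigma_1$-part. So \eqref{eq:mean} gives, for generic $t\in D_1$,
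$$\sum_F(-1)^{\dim F}\tr\bigl(t\mid\Hom_{\mathsf K_F}(\tau_F,\pi^{J_F})\bigr)=m(\pi,\tau)\,\omega_\tau(t),$$
where $\omega_\tau$ is the central character. Thus a virtual character of $D_1$ takes the value $m(\pi,\tau)$ at every generator of $\langle t\rangle$. This value is a rational algebraic integer.
\end{proof}

\begin{proposition}\label{prop:mackey}
For each pair $(L,\tau)$ for $\varphi'$, the sum $R(L,\tau)=\sum_\pi m(\pi,\tau)\pi$ is finite. These sums satisfy the formula of Theorem \ref{thm:main}(1) over $E$. If $\varphi$ is regular, they are irreducible up to sign.
\end{proposition}

\begin{proof}
Choose generic elements $t_1\in D_1(L)$ and $t_2\in D_2(L')$. By Proposition \ref{prop:sections} there is $f_1\in\cV_G(\cB_1)[t_1]$ equal to $\Theta_\tau$ on $\sL[t_1]$. Similarly there is $f_2\in\cV_G(\cB_2)[t_2]$ equal to $\Theta_{\tau'}$ on $\sL'[t_2]$. For $\pi\in\Pi_{[\varphi']}(G)$, Proposition \ref{prop:m} with (a) and (b) gives
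$$\langle\Theta_\pi,f_1\rangle=\frac{m(\pi,\tau)}{|D_1(L)|},\qquad\langle\Theta_\pi,f_2\rangle=\frac{m(\pi,\tau')}{|D_2(L')|}.$$
As $f_1$ is a finite combination of characters, $R(L,\tau)$ is a finite sum. Since $\cB_1\cap\cB_2=[\varphi']$, we obtain
$$\langle f_1,f_2\rangle=\frac{\langle R(L,\tau),R(L',\tau')\rangle}{|D_1(L)|\,|D_2(L')|}.$$

We now compute $\langle f_1,f_2\rangle$ as an integral over $\sL[t_1]$. If $x$ contributes, then $x_{\Sigma_2}$ is central in $L$ by (b), and it equals ${}^gt_2$ for a unique $g\in G(E)/L'(E)$. Then $L\subset{}^gL'$, and equality holds because the centers have the same dimension. For such a $g$, the integral over $\sL[t_1]\cap\sL[{}^gt_2]$ is $|D_1(L)|^{-1}|D_2(L)|^{-1}$ if $\tau\cong{}^g\tau'$ and is zero otherwise, again by (a) and (b). This proves the formula.

Suppose that $\varphi$ is regular and that $g$ fixes $(L,\tau)$. For a character $\lambda'$ of $D_1$, the representations $\tau\otimes\lambda'$ and $\tau\otimes{}^g\lambda'$ are conjugate, so they give the same class of parameters for $G$. By \eqref{eq:separate} we have ${}^g\lambda'=\lambda'$. So $g$ centralizes $D_1$ and lies in $L(E)$, and $R(L,\tau)$ has norm one.
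\end{proof}

\begin{proposition}\label{prop:exhaust}
If $\varphi$ is regular, every $\pi\in\Pi_{[\varphi']}(G)$ equals $\pm R(L,\tau)$ for some pair.
\end{proposition}

\begin{proof}
We argue by induction on $\dim G$, for all $\varphi'$ at once and with the same primes. The parameters of an elliptic twisted Levi $H$ that map into $[\varphi_E]$ are regular, so the proposition holds for each proper $H$. We write $R^H$ for the construction in $H$.

Suppose that $m(\pi,\tau)=0$ for all pairs. Let $t$ be a noncentral $\Sigma_1$-element and let $H=Z_G(t)$. By Proposition \ref{prop:sections}, the restriction of $\Theta_\pi$ to $\sH[t]$, extended by zero, is a finite sum
$$f=\sum_{\rho\in\Pi_{\cB_1}(H)}c_\rho\Theta_\rho .$$
Fix $\rho$ and write $\rho=\pm R^H(L,\tau)$. Choose $t_2\in D_2(L)$ generic for $G$. Then $\Theta_\pi$ vanishes on $\sL[t_2]$ by assumption, and so does $f$. On the other hand, Proposition \ref{prop:m} for $H$ expands $f$ on $\sL[t_2]$ in the characters of the members of $\Pi_{\cB_1}(L)$. These are linearly independent there, because by \eqref{eq:separate} no two differ by a character of $D_2$. The coefficient of $\Theta_\tau$ is $\pm c_\rho$, so $c_\rho=0$. We conclude that $\Theta_\pi$ vanishes on all compact elements with noncentral $\Sigma_1$-part.

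Pull $\pi$ back to $G_{\mathrm{sc}}(E)$. It becomes a sum of conjugate supercuspidal representations. By Clifford theory their number involves only primes dividing the order of $Z(G_{\mathrm{sc}})$. Let $\ell=\ell_{d,1}$. By Lemma \ref{lem:defect}, the reduction of each summand is irreducible, projective and alone in its block. So Theorem \ref{thm:rigid} applies, and $q_E^{\pm1}$ is not an eigenvalue of Frobenius on the Lie algebra of $\hat C/Z(\hat G)^\circ$ modulo $\ell$. Hence Frobenius has no eigenvalue of order $d$ on the cocharacters of this torus. This holds for every $d\ge2$, and for $d=1$ by irreducibility. So $\hat C$ is central. But then $(G,\pi)$ is a pair and $m(\pi,\pi)=1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Gamma=\Gal(E/K)$. Its order has only prime factors greater than $|W|$, so it acts trivially on any set with at most $|W|$ elements. The two base changes give a bijection $\tau\mapsto\tau_E$ from $\Pi_{[\varphi]}(H)$ to $\Pi_{[\varphi_E]}(H_E)^\Gamma$, for every elliptic $H$.

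Let $(L,\tau)$ be a pair over $K$. The virtual representation $R(L_E,\tau_E)$ is $\Gamma$-invariant, by the uniqueness in Proposition \ref{prop:m}. It has at most $|W|$ constituents, so each of them is invariant. It is therefore the base change of a unique element $R(L,\tau)$. Part (1) follows from Propositions \ref{prop:mackey} and \ref{prop:bc}(2).

Let $\varphi$ be regular and let $\pi\in\Pi_{[\varphi]}(G)$. By Propositions \ref{prop:exhaust} and \ref{prop:bc}(2), we have $\pi_E=\pm R(L_E,\tau')$ with $L$ defined over $K$. Since $\pi_E$ is invariant, $\Gamma$ permutes the conjugates of $\tau'$ under the normalizer of $L_E$. There are at most $|W|$ of them, so $\tau'=\tau_E$ for some $\tau$, and $\pi=\pm R(L,\tau)$. Irreducibility and injectivity follow from Proposition \ref{prop:mackey} and part (1).
\end{proof}

\begin{corollary}\label{cor:exist}
Write $\varphi=j\circ\varphi_L$ as in Lemma \ref{lem:factor}. If the totally ramified parameter $\varphi_L$ is the parameter of a representation of $L(K)$, then $\varphi$ is the parameter of a supercuspidal representation of $G(K)$.
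\end{corollary}

\begin{proof}
By Theorem \ref{thm:main}(1) we have $R(L,\tau)\ne0$. Twisting a constituent by a character of $G(K)$ moves its parameter to any member of $[\varphi]$.
\end{proof}

\begin{remark} $ $
\begin{enumerate}
\item If $G$ is semisimple and simply connected, or if $\hat L$ is a torus, then $[\varphi]=\{\varphi\}$. In other cases we have not determined which twist occurs in $R(L,\tau)$.
\item We have not shown that the labelling by pairs is independent of $E$ and the auxiliary primes.
\item When $\varphi$ is not regular, we expect every member of the packet to occur in some $R(L,\tau)$, but the induction in Proposition \ref{prop:exhaust} does not prove this.
\end{enumerate}
\end{remark}

\section{Compatibility with Adrian--Roe}\label{section:AR}

Let $T\subset G$ be an elliptic maximal torus with unramified splitting field $K'$, and let Frobenius act on $\hat T$ by $w\hat\theta$. A character $\chi$ of $T(K)$ is \emph{admissible} if no nontrivial element of $W(K)$ fixes it \cite[\S7]{AR}. Let $\varphi_\chi$ be its parameter. As before, we may twist so that $\chi$ is trivial on $\Lambda$.

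A parameter $\varphi$ with values in $j({}^LT)$ gives, by restriction to $\Weil_{K'}$, a character $\xi_\varphi$ of the coinvariants of $T(K')$. The rectifier of Adrian and Roe is $\mu=\xi_{\varphi_w}^{-1}$, where $\varphi_w$ is the unramified parameter that sends Frobenius to the Tits lift. If $\varphi=j\circ\varphi_\chi$, then $\varphi$ is the product of $\varphi_\chi$ and $\varphi_w$ on $\Weil_{K'}$. Therefore
$$\xi_\varphi\cdot\mu=\chi\circ\Nm_{K'/K},$$
so $\chi$ is the rectified character of $\varphi$.

\begin{theorem}\label{thm:tori}
Let $p$ be any prime, let $\chi$ be any admissible character of $T(K)$, and let $\varphi=j\circ\varphi_\chi$.
\begin{enumerate}
\item There is a bijection $(T',\chi')\mapsto\pi(T',\chi')$ from the $G(K)$-classes of pairs stably conjugate to $(T,\chi)$ onto $\Pi_\varphi$. Thus $\Pi_\varphi$ consists of exactly $|S_\varphi/Z(\hat G)^{\Fr}|$ representations, all supercuspidal.
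\item With $E$ as in \S\ref{section:main}, the base change $\pi(T,\chi)_E$ is the only supercuspidal representation whose character is, up to one sign,
$$\sum_{g\in N_{G(E)}(T)/T(E)}{}^g(\chi\circ\Nm_{E/K})$$
on the elements of $T(E)$ with generic $\Sigma_1$-part or generic $\Sigma_2$-part.
\end{enumerate}
\end{theorem}

\begin{proof}
We first show that $\varphi$ is irreducible and regular. The group $T(K)$ is the product of $\Lambda$ and its maximal compact subgroup. So no nontrivial element of $W(K)$ fixes $\varphi|_{I_K}$. Let $W_0$ be the Weyl group of the roots of $\hat T$ that are trivial on $\varphi(I_K)$. Frobenius has no nontrivial fixed point on $W_0$, so $u\mapsto u^{-1}\Fr(u)$ is a bijection of $W_0$. Its values all have sign $1$, so $W_0=1$. Hence $\hat C=\hat T$ and $S_\varphi=\hat T^{\Fr}$. By the proof of Lemma \ref{lem:standard}, every $z\varphi$ is $\hat T$-conjugate to $\varphi$. Thus $\varphi$ is irreducible and regular, and $[\varphi]=\{\varphi\}$.

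An element that conjugates $j\circ\varphi_{\chi'}$ to $\varphi$ must normalize $\hat C=\hat T$. So the pairs for $\varphi$ are exactly the stable conjugates of $(T,\chi)$. As $\chi$ is admissible, their rational classes are parametrized by $\ker(\HH^1(K,T)\to\HH^1(K,G))$, which is dual to $\hat T^{\Fr}/Z(\hat G)^{\Fr}$ by \cite{Ko}. Part (1) now follows from Theorem \ref{thm:main}.

Base change for $T$ restricts parameters, so $\chi_E=\chi\circ\Nm_{E/K}$. The formula in (2) then follows from Propositions \ref{prop:m} and \ref{prop:mackey}. A supercuspidal representation satisfying it has nonzero scalar product with both of the functions $f_1,f_2$ attached to $(T_E,\chi_E)$ in the proof of Proposition \ref{prop:mackey}. Its parameter therefore lies in $\cB_1\cap\cB_2$, and it occurs in $R(T_E,\chi_E)$.
\end{proof}

Let $\mathcal L(\chi)$ be the set of the $\pi(T',\chi')$. By part (2) and Proposition \ref{prop:bc}(3), its members are characterized in terms of representation theory alone. Part (1) says that
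$$\varphi\longmapsto\mathcal L(\xi_\varphi\cdot\mu)$$
is the correspondence of Fargues and Scholze. For this correspondence and this construction of packets, it proves the existence assertion of \cite[Conj. 8.2]{AR} for all admissible characters.

\begin{corollary}
If $G$ is unramified, then every semisimple parameter that sends inertia into a torus of $\hat G$ is the parameter of an irreducible representation of $G(K)$.
\end{corollary}

\begin{proof}
The parameter is irreducible for some Levi subgroup $M$ of $G$. The connected centralizer of inertia has maximal rank, and any of its maximal tori through $Z(\hat M)^\circ$ lies in $\hat M$ and contains the image of inertia. So for $M$ the group $\hat L$ is a torus. Apply Corollary \ref{cor:exist} to $M$ and take a constituent of the parabolic induction.
\end{proof}

\begin{thebibliography}{DvHKZ}

\bibitem[AR]{AR} M. Adrian and D. Roe, \emph{Rectifiers and the local Langlands correspondence: the unramified case}, arXiv:1307.0469.

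\bibitem[BZSV]{BZSV} D. Ben-Zvi, Y. Sakellaridis and A. Venkatesh, \emph{Relative Langlands duality}, arXiv:2409.04677.

\bibitem[Br]{Br} M. Brou\'e, \emph{On Scott modules and $p$-permutation modules: an approach through the Brauer morphism}, Proc. Amer. Math. Soc. \textbf{93} (1985), 401--408.

\bibitem[BH]{BH} C. Bushnell and G. Henniart, \emph{The essentially tame local Langlands correspondence, III: the general case}, Proc. Lond. Math. Soc. \textbf{101} (2010), 497--553.

\bibitem[Co]{Co} S. Cotner, \emph{Modular functoriality for finite groups}, arXiv:2609.17060.

\bibitem[CF1]{CF1} S. Cotner and T. Feng, \emph{Local Langlands functoriality for Yu's supercuspidals I: Kaletha's parametrization}, arXiv:2609.16381.

\bibitem[CF2]{CF2} S. Cotner and T. Feng, \emph{Local Langlands functoriality for Yu's supercuspidals II: Fargues--Scholze's parametrization}, arXiv:2609.16387.

\bibitem[DvHKZ]{DvHKZ} P. Daniels, P. van Hoften, D. Kim and M. Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties II}, arXiv:2603.24921.

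\bibitem[DHKM1]{DHKM1} J.-F. Dat, D. Helm, R. Kurinczuk and G. Moss, \emph{Moduli of Langlands parameters}, arXiv:2009.06708.

\bibitem[DHKM2]{DHKM2} J.-F. Dat, D. Helm, R. Kurinczuk and G. Moss, \emph{Finiteness for Hecke algebras of $p$-adic groups}, J. Amer. Math. Soc. \textbf{37} (2024), 929--949.

\bibitem[DR]{DR} S. DeBacker and M. Reeder, \emph{Depth-zero supercuspidal $L$-packets and their stability}, Ann. of Math. \textbf{169} (2009), 795--901.

\bibitem[FS]{FS} L. Fargues and P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[Fe]{Fe} T. Feng, \emph{Modular functoriality in the local Langlands correspondence}, arXiv:2312.12542.

\bibitem[FYZ]{FYZ} T. Feng, Z. Yun and W. Zhang, \emph{Arithmetic volumes of moduli stacks of shtukas}, preprint.

\bibitem[Fi]{Fi} J. Fintzen, \emph{Types for tame $p$-adic groups}, Ann. of Math. \textbf{193} (2021), 303--346.

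\bibitem[Fu]{Fu} C. Fu, \emph{Depth-zero local Langlands via shtukas in mixed characteristic}, arXiv:2610.16445.

\bibitem[Ka]{Ka} T. Kaletha, \emph{Regular supercuspidal representations}, J. Amer. Math. Soc. \textbf{32} (2019), 1071--1170.

\bibitem[Ko]{Ko} R. Kottwitz, \emph{Stable trace formula: elliptic singular terms}, Math. Ann. \textbf{275} (1986), 365--399.

\bibitem[LW]{LW} S. Liu and Z. Wang, \emph{Higher period integrals and derivatives of $L$-functions}, preprint, 2025.

\bibitem[Re]{Re} M. Reeder, \emph{Supercuspidal $L$-packets of positive depth and twisted Coxeter elements}, J. Reine Angew. Math. \textbf{620} (2008), 1--33.

\bibitem[SS]{SS} P. Schneider and U. Stuhler, \emph{Representation theory and sheaves on the Bruhat--Tits building}, Publ. Math. IH\'ES \textbf{85} (1997), 97--191.

\bibitem[Sc]{Sc} P. Scholze, \emph{Geometrization of the local Langlands correspondence, motivically}, arXiv:2501.07944.

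\bibitem[Th]{Th} J. Th\'evenaz, \emph{$G$-algebras and modular representation theory}, Oxford University Press, 1995.

\bibitem[TV]{TV} D. Treumann and A. Venkatesh, \emph{Functoriality, Smith theory, and the Brauer homomorphism}, Ann. of Math. \textbf{183} (2016), 177--228.

\bibitem[Yu]{Yu} J.-K. Yu, \emph{Construction of tame supercuspidal representations}, J. Amer. Math. Soc. \textbf{14} (2001), 579--622.

\bibitem[YZ]{YZ} Z. Yun and X. Zhu, \emph{Integral homology of loop groups via Langlands dual groups}, Represent. Theory \textbf{15} (2011), 347--369.

\end{thebibliography}

\end{document}
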